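\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Long oriented paths in oriented graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for all sufficiently large $d$, every oriented graph of minimum semidegree at least $d$ contains every orientation of the path on $2d$ vertices. This proves a conjecture of Stein for all sufficiently long paths. The bound is exact, and no assumption is made on the order of the host graph or on the orientation of the path.
\end{abstract}

\section{Introduction}

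In a graph of minimum degree $d$, the greedy algorithm finds a path with $d$ edges. By classical work of Dirac~\cite{dirac} and of Erd\H os and Gallai~\cite{eg}, there is a path twice as long, provided the graph is connected and has enough vertices.

For an oriented graph $D$, the corresponding parameter is the minimum semidegree $\delta^0(D)$, the smallest of all in- and out-degrees. Again the greedy algorithm finds every oriented path with $\delta^0(D)$ edges. Jackson~\cite{jackson} doubled this for directed paths. (Thomass\'e's conjecture that out-degrees alone suffice here was confirmed very recently~\cite{thom}, following an asymptotic solution in~\cite{rxy}.) Stein proposed that the factor of two is available for every orientation.

\begin{conjecture}[Stein \cite{survey}]\label{conj}
If $D$ is an oriented graph with $\delta^0(D)>k/2$, then each orientation of the $k$-edge path is a subgraph of $D$.
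\end{conjecture}

Most work on Conjecture~\ref{conj} concerns \emph{antidirected} paths, whose edges alternate in direction. Stein and Z\'arate-Guer\'en~\cite{sz} proved this case asymptotically when $k$ is linear in $|V(D)|$. After a series of bounds for general hosts, from Klimo\v sov\'a and Stein~\cite{ks} to Grzesik and Skrzypczyk~\cite{gs}, Gao and Lo~\cite{gl} settled it. Paths with one change of direction were studied by Penev, Taruni, Thomass\'e, Trujillo-Negrete and Tyomkyn~\cite{ptttt}, and settled by Chen, Hou and Zhou~\cite{chz}. Arbitrary orientations are known to appear in special hosts: tournaments~\cite{thomason,ht}, large $n$-vertex oriented graphs of minimum semidegree $(3/8+o(1))n$~\cite{kelly}, and hosts without oriented $4$-cycles~\cite{st}.

Each of these results restricts the path or the host. We remove both restrictions.

\begin{theorem}\label{main}
There is $d_0$ such that for all $d\ge d_0$, every oriented graph $D$ with $\delta^0(D)\ge d$ contains every oriented path on $2d$ vertices. In particular, Conjecture~\ref{conj} holds for all $k\ge 2d_0$.
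\end{theorem}

The bound is sharp, because the blow-up of a directed triangle with parts of size $d$ has no antidirected path on $2d+1$ vertices. Our proof uses compactness and gives no explicit $d_0$.

Section~\ref{sec:sketch} outlines the proof and Section~\ref{sec:prelim} fixes our conventions. Sections~\ref{sec:walks} and~\ref{sec:random} develop a random embedding and determine what can obstruct it. Sections~\ref{sec:hubs} and~\ref{sec:traps} study the obstructions, and Section~\ref{sec:proof} completes the proof. Section~\ref{sec:concl} contains open questions.

\section{Proof sketch}\label{sec:sketch}

\paragraph{Spread walks.}
From any vertex, and along any sequence of directions, there is a random walk that visits each vertex at rate at most $(1+o(1))/(2d)$. This is where the factor of two comes from. We prove it by linear programming duality, and we classify the cases in which the rate cannot be lowered.

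\paragraph{Two halves.}
We embed the two halves of the path separately, starting in the middle. Each half then fits, roughly speaking, into a random set of density $1/2$. If one of them needs a little less, the two can be made disjoint. As $D$ may be arbitrarily large, we can control the embedding only on a set of subexponential size. A hypercontractive inequality excludes collisions elsewhere.

\paragraph{Hubs and traps.}
If no saving is possible, $D$ contains one of two obstructions. The first is built around a nearly regular tournament, a \emph{hub}, and there we embed the path directly. The second is a \emph{trap}: a set $H$ of about $d$ vertices to which the embedding must return at almost every second step. In that case we embed only $o(d)$ vertices and leave the rest as gaps, to be filled at the end. It remains to arrange that at most $|H|$ positions are assigned to $H$, for which we use the exact degree condition.

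\section{Preliminaries}\label{sec:prelim}

\subsection{Asymptotic conventions}

Suppose Theorem~\ref{main} is false. For the rest of the paper, fix a sequence of counterexamples $(D,P)$ with $d\to\infty$. All objects depend on $d$, and limits are taken along a fixed non-principal ultrafilter. Thus every nonnegative quantity is either $o(1)$ or $\Omega(1)$. We often use that a statement which holds for every constant $\eps>0$ also holds when $\eps\to0$ slowly enough. \emph{Positive probability} means probability $\Omega(1)$, and \emph{whp} means with probability $1-o(1)$.

The \emph{measure} of a vertex set $S$ is $\mu(S)=\lim |S|/d$. Sets of edges are measured in units of $d^2$. The words \emph{null}, \emph{almost}, \emph{complete} and \emph{independent} refer to these measures. In Section~\ref{sec:walks} we regard $\mu$ as Loeb measure on the ultraproduct (see~\cite{es}) and ignore null sets. Recall that a measurable set of finite measure agrees, up to a null set, with one given by a sequence of vertex sets.

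\subsection{Notation}

Out- and in-neighbours are called $+$-neighbours and $-$-neighbours. For a sign $\sigma$, let $N^\sigma(v)$ consist of all $\sigma$-neighbours of $v$ if there are at most $10d$, and of $10d$ of them otherwise. A \emph{$\sigma$-step} goes from $v$ to a vertex of $N^\sigma(v)$. Neighbourhoods refer to these sets, although an embedding may use any edge. Since $D$ is oriented, if $X\subseteq A$ and $\mu(A)=1$, then
\begin{equation}\label{avg}
\text{the average of $\mu(N^\sigma(v)\setminus A)$ over $v\in X$ is at least $\mu(X)/2$.}
\end{equation}

The vertices of $P$ are the \emph{positions} $1,\dots,2d$. An interval, read in either direction, gives a word of signs. A position is a \emph{turn} if it is a source or a sink, and \emph{straight} otherwise. An interval or word of length $\ell$ is \emph{nearly directed} if it has $o(\ell)$ turns, and \emph{nearly antidirected} if it has $o(\ell)$ straight positions. The \emph{halves} of $P$ are $[1,d]$ and $[d,2d]$, both read from $d$. We may reverse all edges of $D$ and $P$ whenever convenient.

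\section{Spread walks}\label{sec:walks}

\begin{definition}[chain, load]
Given a vertex $v$ and a word $\sigma_0\dots\sigma_{L-1}$, a \emph{$\gamma$-chain} is a Markov chain $v=X_0,\dots,X_L$ whose steps have these signs and whose transition probabilities are at most $1/(\gamma d)$. Its \emph{load} at $u$ is $\sum_{j\ge1}\Pr(X_j=u)$.
\end{definition}

Any random walk whose conditional step probabilities obey this bound has the same loads as a $\gamma$-chain. In particular, the load vectors form a convex set.

\begin{definition}[hub, core]
A \emph{hub} is a set $K$ with $0<\mu(K)\le2$ in which almost every vertex has in- and out-neighbourhoods of measure $\mu(K)/2$.

A \emph{directed core} is a disjoint union $K\cup H$, where $K$ is a hub and $\mu(K)+2\mu(H)=2$, such that the following holds, possibly after reversing all edges: $K$ is complete to $H$, and almost every $+$-step from $H$ that leaves the core ends in a vertex with almost all its out-neighbours in the core.

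An \emph{antidirected core} is a disjoint union $I\cup M\cup O$ of measure $2$, with $\mu(M)<2$, such that almost all $+$-steps from $I\cup M$ end in $M\cup O$, and almost all $-$-steps from $M\cup O$ end in $I\cup M$.
\end{definition}

In an antidirected core with $m=\mu(M)$, counting degrees shows that $\mu(I)=\mu(O)=1-m/2$, that $I$ is complete to $M$ and $M$ to $O$, and that $M$ is a hub if $m>0$. Call the core \emph{degenerate} if $m=0$, or if $m=1$ and almost no edges go from $I$ to $O$. The latter configuration occurs in the extremal example of~\cite{gl}.

\begin{lemma}\label{local}
Let $\gamma\to0$ and $L\to\infty$ slowly, and fix a vertex and a word of length $L$.
\begin{enumerate}[(a)]
\item Some $\gamma$-chain has load at most $(1+o(1))L/(2d)$ everywhere. This remains true if the sets $N^\sigma(v)$ are replaced by subsets of size $(1-o(1))d$.
\item Let $\mu(Z)<\infty$, and suppose every $\gamma$-chain has load at least $(1-o(1))L/(2d)$ somewhere in $Z$. Then one of the following holds.
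\begin{enumerate}[(i)]
\item $D$ has a hub of measure $2$.
\item The word is nearly directed and $Z$ contains a directed core.
\item The word is nearly antidirected, $Z$ contains an antidirected core, and some $\gamma$-chain has load $(1+o(1))L/(2d)$ almost everywhere on this core.
\item $Z$ contains a set $H$ of measure $1$ which every $\Omega(1)$-chain visits at least $(1/2-o(1))L$ times in expectation.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
By the minimax theorem, it suffices to consider a weight function $w\ge0$ with sum $2d$, supported on $Z$ in case (b), such that every $\gamma$-chain has expected weight at least $(1-o(1))L$. For (a), we need a chain of expected weight at most $(1+o(1))L$.

Let $\psi_j(u)$ be the least expected weight collected after time $j$, given $X_j=u$. It is the mean of the $\gamma d$ smallest values of $w+\psi_{j+1}$ on $N^{\sigma_j}(u)$. Delete these $\gamma d$ neighbours. From now on, walks use only the remaining steps, so each walk of length $L$ from $v$ has weight at least $\psi_0(v)$.

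Let $\delta_1+\dots+\delta_j$ be the least weight of a walk of length $j$ from $v$. Let $A_j$ be a set of measure $1$ of successors of the end of a lightest walk of length $j-1$. Then $\delta_j\ge0$, and
\begin{equation}\label{walk}
w(u_i)+\dots+w(u_k)\ge\delta_i+\dots+\delta_k\quad\text{for every walk $u_i\dots u_k$ with $u_i\in A_i$.}
\end{equation}
Put $\lambda_j=\delta_j+\delta_{j+1}$. We pass to the limit around an arbitrary index, which we rename $1$. Write $A=A_1$, $B=A_2$ and $\Delta=\max\{\lambda_1-\lambda_2,0\}$. We claim that
\begin{equation}\label{key}
2\ge\int w\,d\mu\ge\lambda_1-\Delta/2 .
\end{equation}

\paragraph{Proof of \eqref{key} at a turn.}
Say $\sigma_1=+$ and $\sigma_2=-$. Let $A_\theta=\{u\in A:w(u)<\theta\}$ and $E_\theta=\{u\notin A:w(u)>\lambda_1-\theta\}$. Then
\[
\int w\,d\mu\ge\int_0^{\lambda_1}\bigl(1-\mu(A_\theta)+\mu(E_\theta)\bigr)\,d\theta .
\]
By \eqref{avg} and \eqref{walk}, $\mu(E_\theta)\ge\mu(A_\theta)/2$, so the integrand is at least $1/2$. Let $x$ be the essential infimum of $w$ on $A\cap B$. If $\theta<x$ and $A_\theta$ is not null, then $B\setminus A\subseteq E_\theta$, so $\mu(E_\theta)\ge\mu(A\setminus B)\ge\mu(A_\theta)$. If $\theta>x+\Delta$, then both neighbourhoods of some vertex of $A\cap B$ lie in $A\cup E_\theta$, so $\mu(E_\theta)\ge1$. Hence the integrand is at least $1$ outside $[x,x+\Delta]$, proving \eqref{key}.

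Equality forces the integrand to be $1/2$ on this interval and $1$ elsewhere. So:
\begin{itemize}
\item[(E1)] If $\Delta>0$ and equality holds, then $A$ is a hub, its other out-neighbours form a set $O$ of measure $1/2$, and $A\cap B$ is not null. Also $w\le x$ on $A$, $w\le\delta_2\le x$ outside $A$, and $w\le\lambda_2-x$ outside $A\cup O$.
\end{itemize}

\paragraph{Proof of \eqref{key} at a straight position.}
Say $\sigma_1=\sigma_2=+$, and use only steps allowed at both times. Put $a=\min\{\delta_1,\delta_2\}$, $t=|\delta_1-\delta_2|$ and $\rho=\min\{a,\delta_3\}$. Obtain $w'$ from $w$ by subtracting $t$ on $A$ if $\delta_1>\delta_2$, and on $B$ otherwise. Walks from $A$ with one, two and three vertices have $w'$-weight at least $a$, $2a$ and $2a+\rho$. To see this, split the walk just before its last vertex in the set where we subtracted, and apply \eqref{walk}.

For $u\in A$ let $e(u)=w'(u)-a$. For $u\notin A$ let $g(u)$ be the least value of $e$ on a predecessor of $u$ in $A$, and let $e(u)=g(u)+w'(u)-a\ge0$. For $0<\theta<a$ put $\theta'=\theta-(a-\rho)$, and define
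\begin{gather*}
K_1=\{u\in A:e(u)<\theta\},\qquad R=\{u\notin A:g(u)<\theta\},\\
K_2=\{u\in R:e(u)<\theta'\},\qquad H=(A\cup R)\setminus(K_1\cup K_2).
\end{gather*}
Let $K_3$ be the set of successors of $K_2$ outside $A\cup R$. Set $n_\theta=\one_{A\cup R}+\one_{A\setminus K_1}$ if $\theta'<0$, and $n_\theta=\one_{K_1\cup K_2\cup K_3}+2\cdot\one_H$ if $\theta'>0$.

We have $w'\ge\int_0^a n_\theta\,d\theta$. This is clear on $A$. A vertex $u\notin A$ lies in $R$ for a final segment of values $\theta$, of length $w'(u)-e(u)$ if it is nonempty. It succeeds a vertex of $K_2$ for a final segment of length at most $\min\{\rho,w'(u)\}$. It is counted twice on a set of length at most $\min\{e(u),\max\{w'(u)-\rho,0\}\}$. The inequality follows.

If $\theta'<0$, then $\int n_\theta\,d\mu\ge2-\mu(K_1)/2\ge3/2$ by \eqref{avg}. If $\theta'>0$, we show that $\int n_\theta\,d\mu\ge2$. Put $r=1-\mu(H)\le\mu(K_1)$ and $s=\mu(K_1\cup K_2)$. We may assume $s<2r$. Counting edges inside $K_1\cup K_2$ gives $sr-\mu(K_2)\mu(K_3)\le s^2/2$. As $\mu(K_2)\le s-r<s/2$, we get the strict inequality $\mu(K_3)>2r-s$, as required. Altogether
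\[
\int w\,d\mu\ge t+\tfrac32(a-\rho)+2\rho=\lambda_1-(a-\rho)/2\ge\lambda_1-\Delta/2 .
\]

Suppose equality holds. For almost all $\theta$ with $\theta'>0$ we then have $s=2r$ and $\mu(K_3)=0$. So $K_1\cup K_2$ is null, or is a hub complete to $H$. If $\Delta>0$, then $a=\delta_1$, and the range $\theta'<0$ shows that $w'=a$ on $A$ and that $R$ is a fixed set of measure $1/2$ in this range. That set contains $H$ whenever $\theta'>0$. If $\Delta=0$, let $\theta$ increase to $a$. We obtain:
\begin{itemize}
\item[(E2)] If $\Delta>0$ and equality holds, then $w\le\delta_2$ outside a set of measure $1/2$.
\item[(E3)] If $\Delta=0$ and equality holds, then either $w=2\cdot\one_H$ with $\mu(H)=1$, or the support of $w$ is $K\cup H$, where $K$ is a hub complete to $H$, $\mu(K)+2\mu(H)=2$, and $w<2$ on $K$.
\end{itemize}

\paragraph{Proof of (a).}
By \eqref{key}, each $j$ satisfies $\lambda_j\le2+o(1)$ or $\lambda_j+\lambda_{j+1}\le4+o(1)$. Group the indices greedily into singletons and consecutive pairs accordingly. Summing gives $\psi_0(v)\le\sum\delta_j\le(1+o(1))L$.

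\paragraph{Generic indices.}
As $\sum\delta_j\ge(1-o(1))L$, all but $o(L)$ indices are \emph{generic}, in the following sense. In the limit around them, every group is a singleton with $\lambda_j=2$, or a pair with $\lambda_j>2$ and $\lambda_j+\lambda_{j+1}=4$. Equality holds in \eqref{key} at the first index of each group.

We claim that a pair $\{1,2\}$ has $\sigma_0\ne\sigma_1\ne\sigma_2\ne\sigma_3$. Since $\lambda_3\ge2>\lambda_2$, we have $\delta_4>\delta_2$. So (E2) is impossible, and we may assume (E1). If $\sigma_3=\sigma_2$, walk from $A\cap B$ to a vertex outside $A\cup O$, and then to a vertex outside $A$. This walk has weight at most $\lambda_2+\delta_2$, giving $\delta_4\le\delta_2$, a contradiction.

If $\sigma_0=\sigma_1$, start in $A_0\setminus O$. From $A$, go to $O$ and then out of $A\cup O$. From elsewhere, go to a vertex outside $O$, and if it lies in $A$, continue to $O$. In either case we find a three-vertex walk of weight at most $\lambda_2+\delta_2$, so $\lambda_0\le\lambda_2<2$. Then $\{-1,0\}$ is a pair with $\sigma_0=\sigma_1$, which we have just excluded. This proves the claim. It follows that
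\begin{equation}\label{straight}
\text{if $\sigma_0=\sigma_1$, then $\lambda_0=\lambda_1=2\le\lambda_2$, and (E3) applies.}
\end{equation}

\paragraph{Proof of (b).}
If $w=2\cdot\one_H$, we have (iv). Assume this is not so, and that (i) fails. Let $S$ be the support of $w$. The chain from (a) has expected weight $(1-o(1))L$, so its load is $(1+o(1))L/(2d)$ almost everywhere on $S$. Thus $\mu(S)\le2$.

Suppose $\sigma_0=\sigma_1\ne\sigma_2$ at a generic index. By \eqref{straight}, $S=K\cup H$ with $0<\mu(H)<1$. Start in $A_2\setminus H$. From $K$ we can step out of $S$, and from outside $S$ we can step to a vertex outside $H$. Hence $\lambda_2<2$, a contradiction. So the word is directed or antidirected around almost every index.

Suppose it is directed around a generic index. Then all $\lambda_j$ equal $2$, and we may assume $\delta_1\ge1$. Every walk from $A_1$ with $k$ vertices has weight at least $k$. We can therefore repeat the argument for straight positions with $t=0$ and $a=\rho=1$, obtaining $S=K\cup H$ and $\mu(S)<2$. Here $w\le2$ on $A$, and $w\le2(1-g)$ on $H\setminus A$. So each vertex of $H$ ends a walk from $A$ with $k\le2$ vertices and weight at most $k+1$. Such a walk cannot continue through two vertices outside $S$. Thus $S$ is a directed core.

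Suppose the word is antidirected around a generic index. For some $c>0$, each neighbourhood has a positive measure of vertices of weight at most $2-c$. Call a random vertex \emph{spread} if it takes each value with probability $O(1/d)$. If a walk from $A_1$ can reach a spread vertex outside $S$, step to a random neighbour of weight at most $2-c$. Either this lies outside $S$ with positive probability, or, by counting edges, it almost surely has $\Omega(d)$ neighbours outside $S$ of the opposite sign. After conditioning, we are again at a spread vertex outside $S$ within two steps. Iterating gives walks with $k$ vertices and weight at most $(1-c/2)k+O(1)$, contrary to \eqref{walk}.

So the sets $X$ and $Y$ reached from $A_1$ with positive density, as sources and as sinks respectively, lie in $S$. Each has measure at least $1$, and almost every vertex of $X\cap Y$ has both neighbourhoods in $X\cup Y$. (This is the counting behind the connected antimatchings of~\cite{sz}.) Hence $\mu(S)=2$, and $S$ is an antidirected core with $M=X\cap Y$.

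The last two cases exclude each other, so (ii) or (iii) holds.
\end{proof}

\section{Random embeddings}\label{sec:random}

A \emph{start} is an embedding $Q$ of an interval of $o(d)$ positions containing $d$. A \emph{branch} extends $Q$ to one end of $P$; we identify it with its set of new vertices. A set is \emph{small} if it has at most $\exp(d^{o(1)})$ elements.

\subsection{Making two branches disjoint}

Let $V_a$ contain each vertex of $D$ independently with probability $a$. A family of vertex sets \emph{fits in $(a,W)$} if it has a member $X$ with $X\cap W\subseteq V_a$. It \emph{nearly fits} if we allow one exception in $X\cap W$, called the \emph{special} vertex.

We use a hypercontractive inequality of Ahlswede and G\'acs~\cite{ag}. Let $a+b<1$, and put each vertex independently into $V_a$, into $V_b$, or into neither. Then there is $q=q(a,b)<2$ such that
\begin{equation}\label{hyper}
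\mathbb E[f(V_a)g(V_b)]\le\|f\|_q\|g\|_2\qquad\text{for all }f,g\ge0 .
\end{equation}

\begin{lemma}\label{merge}
Let $\mathcal X,\mathcal Y$ be families of sets of size at most $2d$, and let $a,b>0$ be constants with $a+b<1$.
\begin{enumerate}[(a)]
\item Suppose $\mathcal X$ fits in $(a,W)$ whp for every small $W$. Then there is a small $W^*$ such that, if $\mathcal Y$ nearly fits in $(b,W^*)$ with positive probability, the families have disjoint members. If $\bigcup\mathcal X$ is small, it can serve as $W^*$.
\item The families also have disjoint members if, for every small $W$, both nearly fit in $(0.06,W)$ whp, and $\mathcal X$ does so with no special vertex or with two different choices of it.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $N=\lceil d^{\log d}\rceil$ and $W_0=\emptyset$. Given $W_i$, choose a member $X_i$ that fits in $(a,W_i)$, as a function of $V_a$; put $X_i=\emptyset$ if there is none. Obtain $W_{i+1}$ by adding all $u$ with $\Pr(u\in X_i)\ge1/N$. Let $W^*=W_N$, and choose $Y$ for $(b,W^*)$ as a function of $V_b$ in the same way.

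For a uniformly random $i<N$, every vertex lies in $X_i\setminus W_i$ with probability at most $2/N$. By \eqref{hyper} and Cauchy--Schwarz,
\[
\mathbb E|(X_i\setminus W_i)\cap Y|\le\sum_u\Pr(u\in X_i\setminus W_i)^{1/q}\Pr(u\in Y)^{1/2}\le 2d\,(2/N)^{1/q-1/2}=o(1).
\]
The only other possible common vertex is the special vertex of $Y$. Given $V_b$, it lies in $V_a$ with probability at most $a/(1-b)<1$. This last observation alone suffices if $W^*=\bigcup\mathcal X$.

(b) Argue in the same way with the union of the two members of $\mathcal X$. Each of the at most three special vertices lies in the other random set with probability below $0.07$. Choose the member whose special vertex differs from that of $Y$.
\end{proof}

\subsection{Plans}

Consider a random process that embeds vertices one at a time. Let $\pi_t(u)$ be the probability, given the past, that step $t$ picks $u$. The \emph{hazard} of $u$ is $\sum_t\pi_t(u)$. We write $p(u)=\prod_t(1-\pi_t(u))$ and call $1-p(u)$ the \emph{load} of $u$. The next lemma is a case of the soft local time coupling of Popov and Teixeira~\cite{pt}.

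\begin{lemma}\label{clock}
Suppose some steps are designated, each before it is taken, and $\pi_t(u)\le d^{-1/20}$ for $u\in W$ at these steps. The process can be coupled with independent standard exponential variables $\xi_u$ so that whp every $u\in W$ picked at a designated step has $\xi_u\le h(u)+d^{-1/50}(1+h(u))$. Here $h(u)$ is its hazard from designated steps.
\end{lemma}

\begin{proof}
Give $u$ a clock showing $\xi_u$. At a designated step, run the clocks down at speeds $\pi_t(u)$ and pick the first vertex to reach zero. This gives the correct law, and the durations of the steps are standard exponential variables, independent of each other and of the process. Conditional on the process, apply Bernstein's inequality to the $O(d^2)$ vertices of positive hazard.
\end{proof}

In particular, branches produced with load at most $a-\Omega(1)$ on $W$ fit in $(a,W)$.

Fix a start $Q$, a null set $F\supseteq Q$ and a small set $W$. Let $U$ consist of $F$ and the vertices used so far, and put $r=1-|U|/d$. Every vertex has at least $rd$ unused neighbours of each sign. Let $L$ and $1/\gamma$ tend to infinity slowly in terms of $d/|F|$, and let $\eta\to0$ still more slowly. The \emph{main phase} of a \emph{plan} runs the following blocks until the branch is complete or $r=\eta$.

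\paragraph{Near blocks.}
At a vertex of $W$, choose a $\gamma$-chain along the next positions, from a small family fixed in advance. Follow it, but replace its transition probabilities $\kappa(x,u)$ by probabilities proportional to $\kappa(x,u)/p(u)$ for $u\notin U$. The block is \emph{ordinary} if it uses the chain of Lemma~\ref{local}(a).

\paragraph{Far blocks.}
At a vertex outside $W$, call $(u,\sigma)$ \emph{forced} if $u$ has at least $rd/100$ unused $\sigma$-neighbours in $W$. Remove $U\cup W$ from all neighbourhoods. Add a large regular tournament, and give each forced pair $d$ neighbours in it. Lemma~\ref{local}(a), applied with degree $0.99rd$, gives a chain of bounded length, with transition probabilities $O(1/(rd))$ and load at most $0.52/(rd)$ per step. Follow it without repeating vertices. On meeting a forced pair, step instead to a uniformly random unused neighbour in $W$ and end the block.

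\medskip
A plan has \emph{error} $e$ if each near block has expected load at most $(1/2+e)/d$ per step, apart from exceptional steps of total hazard at most $e$ at each vertex. A plan may begin with exceptional steps. It may also skip positions, but then it must skip at least $2\eta d$, so that it finishes within the main phase.

\begin{lemma}\label{process}
For a plan of error at most $1/100$, the following hold throughout the main phase with probability at least $1-\exp(-d^{1/4})$.
\begin{enumerate}[(a)]
\item We have $p(u)\ge0.9r$ for $u\notin U$. The hazard gathered while $r$ falls from $r_1$ to $r_2$ is at most $0.6\log(r_1/r_2)+0.02$.
\item Near blocks add to the load of a vertex at most the loads of their chains, up to a total error $o(1)$. Far blocks add $o(1)$ on $W$.
\item For each set $S$ in a small family fixed in advance, the designated near blocks use at most $o(d)$ more vertices of $S$ than the total load of their chains on $S$.
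\end{enumerate}
\end{lemma}

\begin{proof}
Stop the process if (a) fails. For a function $g$ with values in $[0,1]$, the sum $\sum_{u\notin U}g(u)/p(u)$ is a martingale with increments $O(1/\eta)$. By Azuma's inequality it stays within $|F|+d^{2/3}$ of $\sum_u g(u)$, for all $g$ in any given small family.

Take the functions $g(u)=\gamma d\,\kappa_j(x,u)f(u)$, for all our chains and all states $x$ they can reach. Here $f(u)$ is the conditional expectation, given $X_{j+1}=u$, of $1$, of $\one_S(X_k)$, or of $\gamma d\,\kappa_k(X_k,z)$. Backward induction on $j$ shows that a near block gives these quantities the same expectations as its chain does, up to $O(L(|F|+d^{2/3})/(\gamma d))$. Also, a step from $x$ lowers $p(z)$ by at most $(1+o(1))\kappa(x,z)$. Azuma's inequality over the blocks now gives (b) and (c) for near blocks.

Far blocks are treated in the same way, listing the vertices in the order in which they first occur in a chain. A far block that enters $W$ is followed by a near block, so such blocks have total hazard $O(1/(\eta L))=o(1)$. While $p\ge0.9r$, all other blocks have expected hazard at most $0.6/(rd)$ per step. This maintains (a).
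\end{proof}

\paragraph{The ending.}
At most $2\eta d$ positions remain after the main phase. Let $c_0$ be a small absolute constant. If $W$ was visited during the last $c_0d$ steps, we finish by moving to uniformly random unused neighbours.

Otherwise the plan \emph{escapes}. It then avoids only the vertices of the half it is building, and moves outside $W$ as long as it can. When it cannot, it moves to some neighbour in $W$, which is the special vertex, and finishes uniformly at random. Such a neighbour exists because the half has at most $d$ edges. For the half $[1,d]$ there are at least two.

\begin{lemma}\label{ending}
Whp each uniform step of the ending has $\Omega(\eta^{0.6}d)$ choices. So these steps have total hazard $o(1)$.
\end{lemma}

\begin{proof}
Condition on the process up to $r=0.1$. Consider a visit to $z\in W$ at $r=r_0\le2c_0$; during an escape, take $r_0=\eta$. By Lemmas~\ref{clock} and~\ref{process}(a), the vertices used in the main phase since $r=0.1$ have $\xi_u\le0.6\log(1/r_0)+O(1)$.

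Call a vertex \emph{depleted} if, for some sign, fewer than $c\,r_0^{0.6}d$ of its neighbours were unused at $r=0.1$ and have a larger clock. For a suitable absolute constant $c$, Chernoff's bound shows that a given vertex is depleted with probability at most $\exp(-c\,r_0^{0.6}d)$. Use Markov's inequality and a union bound over $z$ and the time. Whp, the simple random walk from $z$ along the remaining positions meets a depleted vertex with probability at most $\exp(-c\,r_0^{0.6}d/2)$. Hence it is equally unlikely to meet a vertex with fewer than $c\,r_0^{0.6}d$ neighbours left unused by the main phase so far.

Apply this to the last visit before the uniform steps. At most $3r_0d$ steps follow it. Until the true process meets such a vertex, each path is at most $\exp(O(r_0\log(1/r_0)d))$ times as likely as under the simple random walk. For small $c_0$, the lemma follows.
\end{proof}

\subsection{Ruling out escapes}

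\begin{lemma}\label{standard}
Let $Q$ be a single vertex. For either half, every constant $a>1/2$ and every small $W$, the branches of $Q$ fit in $(a,W)$ whp.
\end{lemma}

\begin{proof}
Put $k=d^{1/10}$, and let $R$ be a random subset of $W$ of density $d^{-1/10}$. We precede the ordinary plan by the following walk. If fewer than $d^{9/10}$ unused neighbours lie in $W$, move to a uniformly random unused neighbour outside $W$. Otherwise move to one in $R$. Stop at the first visit to $W$ after at least $k$ steps, or when $r=0.1$.

Given the randomness for steps of the first kind, the walk is determined by at most $k+1$ vertices of $W$. So by a union bound, whp every step has at least $d^{4/5}/2$ choices. Moreover $p\ge r-o(1)$, so Lemmas~\ref{process} and~\ref{ending} apply afterwards.

Suppose the walk stops at $z\in W$ at time $t$, and let $B_1$ be its last $k$ steps. Whp there is another path $B_2$, which the walk could have taken from time $t-k$ to $z$, sharing at most $k/2$ vertices with $B_1$. Indeed, given $R$ and the history up to time $t-k$, any $z$ for which this can fail is reached with probability at most $2^k(2k/d^{4/5})^{k/2}=o(1/(d|W|))$.

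Let the rest of the plan avoid $B_2$ as well. When an escape cannot continue, there are at least $k/2$ neighbours that are unused or lie in $B_1\triangle B_2$. If one lies in $B_1\triangle B_2$, take it and keep the other path. Lemma~\ref{ending} applies to this vertex, as $B_1\cup B_2$ is known at $r=0.1$. Otherwise choose uniformly among them. No special vertex is needed, so the branch fits in $(a,W)$.

This proves the lemma unless the half is \emph{free}, meaning that every small set lies in a small $W$ for which the walk reaches $r=0.1$ with positive probability. For a free half, repeat the walk with fresh sets $R$ until this happens. The remaining load on $W$ is at most $0.05+o(1)$, so the branches nearly fit in $(0.06,W)$ whp. For the half $[1,d]$, we can finish from each of two choices of the special vertex. Now Lemma~\ref{merge}(b) embeds $P$ if both halves are free, and Lemma~\ref{merge}(a) does so if just one is.
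\end{proof}

\begin{lemma}\label{noescape}
Fix $Q$, $F$ and a side, and suppose we have a plan of error at most $c_0/10$ for each small $W$. Then every small set lies in a small $W$ for which whp the plan does not escape.
\end{lemma}

\begin{proof}
An escaping plan spends almost $c_0d$ steps in far blocks. So if the lemma fails, the branches on this side nearly fit in $(1/2-c_0/4,W)$ with positive probability, for every small $W$. These branches need only avoid the part of $Q$ in their own half. If that part is a single vertex, Lemmas~\ref{merge}(a) and~\ref{standard} embed $P$.

In general, apply the case just proved to the ordinary plan for the other half, started at position $d$ and avoiding $Q$. Its branches fit in $(a,W)$ whp for all $a>1/2$ and all small $W$. Again Lemma~\ref{merge}(a) embeds $P$.
\end{proof}

\section{Hubs}\label{sec:hubs}

We first show that a hub can absorb all remaining positions. The last step of the proof is absorption by switching, as used for trees in~\cite{km}.

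\begin{lemma}\label{hubfill}
Let $K$ be a hub, and let $R$ be a typical random subset of $K$ of constant density. Consider a partial embedding of $P$ avoiding $R$. Suppose its missing positions form an interval of linear length at an end of $P$, and other intervals of total length $o(d)$, each with at least three positions. Suppose that every vertex of $K$ has $\Omega(d)$ neighbours of each sign in $R$, and that each vertex bordering an interval has $\Omega(d)$ of the required sign. If $K$ has at least as many unused vertices as there are missing positions, the embedding extends to $P$.
\end{lemma}

\begin{proof}
Let $S\subseteq K$ have positive measure. The vertices of $K$ with almost no in-neighbours in $S$ are complete to $S$, so they have measure less than $\mu(K)/2$. The same holds for out-neighbours. Hence any two sets of positive measure are joined by $\Omega(d^3)$ two-edge paths of each orientation. This also holds in $R$, so we can fill the short intervals, and join any two of our vertices using three more.

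Call a vertex \emph{regular} if it has the degrees required in a hub. Let $v$ be regular. For almost all $u\in K$, the sets $N^+(u)\cap N^+(v)$ and $N^-(u)\cap N^-(v)$ have positive measure in $K$. Indeed, their measures agree, and the vertices $u$ for which they vanish all have the same out-neighbourhood in $K$, so they form a null set.

Begin the long interval with $\eps d$ disjoint random three-vertex paths on regular vertices of $R$, joined as above, where $\eps$ is a small constant. Whp, for all regular $e,v$ and each sign $\sigma$, there are $\Omega(d)$ of them whose middle vertex is a $\sigma$-neighbour of $e$ and could be replaced by $v$.

Lengthen $P$ if necessary, so that we must use all of $K$. Set aside a random set of regular vertices of $R$, of density slowly tending to zero. Partition the other unused vertices of $K$ into $o(d)$ transitive tournaments. Each contains every oriented Hamilton path, and we join these paths through the set put aside, ending in a regular vertex. Now $o(d)$ regular vertices remain. For each of them, let it replace a suitable middle vertex, and append that middle vertex to the end of the path.
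\end{proof}

\begin{proposition}\label{nocore}
\begin{enumerate}[(a)]
\item $D$ has no hub of measure $2$.
\item If $P$ is nearly directed, $D$ has no directed core.
\item If $P$ is nearly antidirected, every antidirected core is degenerate.
\item No directed core lies in an antidirected core.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z$ be a core violating (a), (b) or (c), with hub $K$ of measure $m$; in (a) take $H=\emptyset$. Discard a null set so that all degree conditions hold at every vertex, up to $o(d)$. Let $n=2d-|K|-2|H|$ in (a) and (b), and $n=2d-|Z|$ in (c). Then $n=o(d)$. Choose $\ell=o(d)$ much larger than $|n|+1$, and in (c) much larger than the number of straight positions.

\paragraph{Finding $n$ extra vertices.}
We find disjoint paths with one or two edges, each starting in $K$, which together have at least $n$ vertices outside $Z$. The word of each will occur $\Omega(\ell)$ times among the last $\ell$ positions.

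If both signs are this frequent, as in (c), choose single edges greedily; every vertex has at least $2d\ge|Z|+n$ neighbours. Single edges also suffice if $H$ is not null and the sign $-$ is frequent, since $K$ has a positive measure of in-neighbours outside $Z$. So we may assume that almost all the signs are $+$.

While $n>0$ and some vertex outside $Z$ has $|K|/5$ in-neighbours and $|K|/5$ out-neighbours in $K$, add it to $K$. This lowers $n$. Next, for each $v\in K$ choose $\max\{d-|H|-|N^+(v)\cap K|,0\}\le|K|/2$ edges from $v$ leaving $Z$. There are at least $n|K|/2$ of these in total.

Call a head \emph{high} if it receives more than $|K|/2$ of them. Give value $2$ and weight $1/|K|$ to edges with high heads, and value $1$ and weight $2/|K|$ to the others. The weights form a fractional matching of value at least $n$ in a bipartite graph. Hence there is a matching of value at least $n$ with at most $n$ edges. A high head has fewer than $|K|/5$ out-neighbours in $K$, so it has $\Omega(d)$ outside $Z$. Extend each edge with a high head by one more edge.

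Now embed the last $\ell$ positions, starting in $K$. Inside $K$ we can reach the first vertex of any of our paths at the next suitable position. After traversing it, stay outside $Z$ and the other paths for as long as possible. When this fails, the current vertex has neighbours of measure $1$ in $Z$. Either $\Omega(d)$ of them lie in $K$, or we are in (c) and it has $\Omega(d)$ in each of $I$ and $O$. So we return to $K$ within two steps. In this way we use at least $n$ vertices outside $Z$, and none in $H$.

It remains to place $2|H|$, or $|I\cup O|$, vertices outside $K$. Then Lemma~\ref{hubfill} finishes the embedding. For (a) there is nothing to do.

\paragraph{Directed cores.}
Let $C$ be the set of vertices outside $Z$ with almost all out-neighbours in $Z$. Each vertex of $H$ has out-neighbours of measure at least $m/2$ in $C$, and on a subset of $H$ of measure $x$ the average is at least $(m+x)/2$. Each vertex of $C$ has in-neighbours of measure at most $m/2$ in $H$. So the subset has out-neighbours of measure at least
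\begin{equation}\label{hall}
\max\{m/2,\ x+x^2/m\}
\end{equation}
in $C$. By Hall's theorem, we can match each $h\in H$ to an unused $c(h)\in C$.

Order $H$ greedily, following $c(h)$ by a new out-neighbour in $H$ whenever possible. If this fails when $j$ vertices of $H$ remain, then $c(h)$ has at least $|K|/2+j-o(d)$ out-neighbours in $K$. In particular $j\le|K|/2+o(d)$. In order of increasing $j$, bridge these breaks by distinct vertices of $K\setminus R$, where $R$ has density $1/10$. We obtain a directed path through all $h$ and $c(h)$ that uses at most about half of $K$. Cut it into $o(d)$ pieces that fit the directed intervals of $P$, and apply Lemma~\ref{hubfill}.

\paragraph{Antidirected cores.}
We cover all but at most $(m-\Omega(1))d$ vertices of $I\cup O$ by $o(d)$ antidirected paths. If $m>1$ we need no paths. If $m=1$ we use that the edges from $I$ to $O$ are not null.

If $m<1$, these edges form a bipartite graph of minimum degree $(1-m-o(1))d$. Take a maximal family of disjoint paths of the same even order, slowly tending to infinity. The uncovered sets $I',O'$ span almost no edges, so their common measure is at most $m/2$. If it equals $m/2$, then $I'$ is complete to $O\setminus O'$, and $I\setminus I'$ to $O'$. We can then trade a small proportion of the paths for twice as many.

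Join the remaining vertices of $I$, and those of $O$, into antidirected paths through vertices of $K\setminus R$, where $R$ is sparse enough. Cut all paths into $o(d)$ pieces that fit the antidirected intervals of $P$, and apply Lemma~\ref{hubfill}.

\paragraph{Proof of (d).}
Suppose $K\cup H\subseteq I\cup M\cup O$. By (a), $H$ is not null. Each vertex of $C$ has a positive measure of out-neighbours in $M\cup O$: this is clear if $\mu(I)<1$, and otherwise the core is bipartite and contains no hub. So almost all of $C$ lies in the antidirected core. By \eqref{hall}, that core has measure greater than $m+2\mu(H)=2$, a contradiction.
\end{proof}

\section{Traps}\label{sec:traps}

\subsection{Definitions}

Let $\mu(H)=1$. Let $I=Y_+$ be the set of vertices outside $H$ with at most $\eps d$ out-neighbours outside $H$, where $\eps\to0$ slowly. Define $O=Y_-$ in the same way with in-neighbours. Thus $I$ is complete to $H$, and $H$ to $O$.

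A pair of signs $(\sigma,\tau)$ \emph{returns} if almost every $\sigma$-step leaving $H$ ends in $Y_\tau$. By \eqref{avg}, at most one pair with first sign $\sigma$ returns. If $(\sigma,\sigma)$ returns, then $\mu(Y_\sigma)=\infty$, as each vertex of $Y_\sigma$ ends only $o(d)$ such steps. If $(\sigma,-\sigma)$ returns, then $\mu(Y_{-\sigma})\ge1/2$, with equality only if $H$ is a hub; and $\mu(Y_{-\sigma})\ge1$ if $H$ is independent. Also,
\begin{equation}\label{closed}
\parbox{0.85\linewidth}{if $(+,-)$ returns and $\mu(O)<2$, then almost every vertex outside $H\cup O$ receives $o(d)$ edges from $H$.}
\end{equation}

\begin{definition}[trap]
The set $H$ is a \emph{trap} if some pair returns and the following holds: if $H$ is not independent and $(\sigma,-\sigma)$ returns with $\mu(Y_{-\sigma})<2$, then $(-\sigma,\sigma)$ returns too. A trap is \emph{flexible} if it is not independent, both $(+,-)$ and $(-,+)$ return, and $\min\{\mu(I),\mu(O)\}\le1$. Otherwise it is \emph{rigid}.
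\end{definition}

In a rigid trap, every returning pair $(\sigma,\tau)$ has $\mu(Y_\tau)\ge1$. If equality holds, we call $Y_\tau$ a \emph{partner} of $H$. Then both sets are independent, and $Y_\tau$ is a rigid trap with partner $H$. They form a \emph{couple} $(A,B)$, named so that $A$ is complete to $B$.

The \emph{classes} of a trap are $H$ and the sets $Y_{-\sigma}$ for which $(\sigma,-\sigma)$ returns, cut down to measure $2$ if larger. Discarding null sets, we assume that each $h\in H$ is adjacent to almost all of each other class. We also assume, for each returning $(\sigma,\tau)$, that $N^\sigma(h)\setminus(H\cup Y_\tau)$ is null, and that $h$ is a $\tau$-neighbour of the end of almost every $\sigma$-step leaving $H$.

\paragraph{Gaps and flips.}
A \emph{gap} in a partial branch is an interval of at least three missing positions between two vertices of $H$, whose word splits into returning pairs. We require that the first of these vertices has $d/10$ neighbours of the next sign outside $H$. The positions of a gap count as lying alternately in the appropriate $Y_\tau$ and in $H$.

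In a flexible trap, a \emph{flip} replaces a stretch $H,O,H,\dots,O,H$ with $j\ge1$ positions in $O$ by a stretch $H,H,I,H,\dots,I,H,H$ with $j-1$ positions in $I$, or conversely. It uses two edges inside $H$ and one more position in $H$.

\paragraph{The $H$-walk.}
Two consecutive positions form a \emph{double} if both lie in $H$, and a \emph{miss} if neither does. Fix a small constant $c=c(H)$. The \emph{$H$-walk} obeys the following rules.
\begin{itemize}
\item Once outside $H$, it stays outside whenever it has $2cd$ ways to do so. It also avoids the classes of measure $1/2$ if this leaves $2cd$ choices.
\item On entering $H$, it looks at the next two signs $(\sigma,\tau)$. If they return, it picks a vertex with $d/10$ $\sigma$-neighbours outside $H$ and continues to $Y_\tau$. Otherwise it picks vertices so that a miss follows.
\item It takes no step inside a partner, and uses no edge from $B$ to $A$ in a couple containing $H$.
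\end{itemize}
For small $c$, there are at least $cd$ choices at each step. The walk has no doubles, except that it may need one if it starts in $H$. If two or more successive pairs return, it may leave them as a gap. When it always does so, it embeds $O(1)$ vertices per miss.

\begin{lemma}\label{traps}
Two traps with a common returning pair are almost equal or almost disjoint. A degenerate core contains a trap. The set $H$ in Lemma~\ref{local}(iv) is a trap, and there the random $H$-walk has $o(L)$ misses in expectation.
\end{lemma}

\begin{proof}
Let $(\sigma,\tau)$ return for $H$ and $H'$, and suppose $0<\mu(H\cap H')<1$. Almost no $\sigma$-step from $H\cap H'$ leaves $H\cup H'$. By \eqref{avg}, both $H'\cap Y_\tau(H)$ and $H\cap Y_\tau(H')$ have positive measure. These sets are complete to each other in both directions, which is impossible.

In a degenerate core, take $I$ if $m=0$ and $M$ if $m=1$.

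In (iv), the $H$-walk has $o(L)$ misses because it has at most one double. So some pair returns. Suppose $H$ is not independent, $(+,-)$ returns with $\mu(O)<2$, and $(-,+)$ does not. Then no other pair returns, so the word is nearly antidirected. In a short antidirected interval without a miss, take one step inside $H$. Now $H$ is at the sinks, so a miss ending at a sink soon follows. This sink almost surely lies outside $O$, and \eqref{closed} gives a second miss. Doing this throughout contradicts (iv).
\end{proof}

\subsection{Finding an absorber}

\begin{definition}[absorber, skeleton]
An \emph{absorber} for a trap $H$ consists of a start and a random partial branch. We require that, for any given family $\mathcal S$ of $O(d)$ sets of size $O(d)$, the following hold with positive probability.
\begin{enumerate}[(i)]
\item The missing positions form $o(d)$ gaps of total length $2sd$, where $s=\Omega(1)$.
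\item Apart from a fixed null set, the branch lies in a random set $V_b$ coupled with it, for a constant $b<1/2$.
\item The branch has at most $(1/2-s)|S|+o(d)$ vertices in each $S\in\mathcal S$.
\end{enumerate}
A \emph{skeleton} is a partial branch with $o(d)$ vertices whose missing positions form gaps. If $H$ is rigid, it must have no double in $H$ or in a partner after its first step.
\end{definition}

A skeleton is an absorber with $s=1/2-o(1)$.

\begin{proposition}\label{absorber}
Some trap has an absorber.
\end{proposition}

\begin{proof}
Fix an image $x$ of position $d$, and a half. Call a small set $W$ \emph{bad} if there is no constant $b<1/2$ for which the branches nearly fit in $(b,W)$ with positive probability. Bad sets exist: take the union of the sets $W^*$ given by Lemmas~\ref{merge}(a) and~\ref{standard}, as $b$ slowly approaches $1/2$. Assume there is no absorber. We claim that for every bad $W$,
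\begin{equation}\label{dichotomy}
\parbox{0.85\linewidth}{the half is nearly directed and $W$ contains a directed core, or it is nearly antidirected and $W$ contains a non-degenerate antidirected core.}
\end{equation}

By Lemma~\ref{clock}, there is $\zeta_0=o(1)$ such that every process as in that lemma \emph{succeeds} with probability $o(1)$. Here success means completing the branch with load at most $1/2-\zeta_0$ on $W$, ignoring the special step. In particular, a plan of error $o(1)$ whp spends $o(d)$ steps in far blocks.

\paragraph{The first phase.}
Fix a constant $\eps>0$ and run the ordinary plan for $\eps d$ steps. Sample $\log^3d$ of its near blocks at random. Let $\rho(u)$ be the average load of their chains at $u$, divided by $L/(2d)$. Whp every load is at most $(\rho(u)+o(1))\eps/2$, and no continuation succeeds with probability more than $o(1)$.

The sample has a small number of possible values. Fix a value of probability at least $\exp(-d^{o(1)})$, conditional on which these statements hold whp. Lemma~\ref{process} survives this conditioning. As $\sum\rho(u)=2d$, Lemma~\ref{traps} shows that $\{u\in W:\rho(u)\ge1/2\}$ contains at most $16$ traps, up to null sets. Let $\mathcal F$ be the set of these.

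\paragraph{The second phase.}
For $H\in\mathcal F$, let $J_k(H)$ be the set of positions followed by $k$ returning pairs. Let $L'\to\infty$ so slowly that $|J_k(H)\setminus J_{L'}(H)|=o(d)$ whenever $k\to\infty$. A \emph{gate} is a vertex of $H$ at a position of $J_{L'}(H)$ that has $d/10$ neighbours of the next sign outside $H$.

From a gate we can run an \emph{$H$-block} of length $2L'$. It alternates between nearly uniform vertices of $H$ and uniform neighbours in the appropriate class, or in $Y_\sigma$ for a pair $(\sigma,\sigma)$. If $H$ is flexible, it flips nearly the whole block with probability $1/2$. Its load is at most $(1+o(1))/(2d)$ per step. This uses that classes have measure at least $1$ (at least $1/2$ if $H$ is flexible), and that a vertex of $Y_\sigma$ ends $o(d)$ $\sigma$-steps from $H$.

Choose new parameters $L,\gamma,\eta$ varying much more slowly than $L'$. Then let $\zeta\to0$ so slowly that $\zeta^5$ dominates $\zeta_0$ and all errors so far. Let $Z=\{u\in W:\rho(u)\ge1-\zeta\}$, so that $\mu(Z)\le2$. At each vertex of $W$ where a block begins, use the first rule that applies.
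\begin{enumerate}[(R1)]
\item If some $\gamma$-chain of length $L$ reaches a gate with probability at least $1/10$, follow it. On reaching a gate, run the $H$-block.
\item If some $\zeta$-chain of length $L$ has load at most $(1-\zeta)L/(2d)$ on $Z$, use it with probability $\zeta^3$. Otherwise use an ordinary block.
\item Use an ordinary block.
\end{enumerate}
The attempts in (R1) take $O(dL/L')$ steps whp, and are exceptional. The final load on $W\setminus Z$ is at most $1/2-\zeta\eps/2+O(\zeta^2)$. If (R2) governs $\zeta d$ steps, the load on $Z$ is at most $1/2-\zeta^5/3$ and we succeed. So whp (R2) governs $o(d)$ steps.

Lemma~\ref{local}(b) applies to every block governed by (R3), and Proposition~\ref{nocore} excludes (i). Suppose (iv) holds, or (iii) with a degenerate core. Then there are $H\in\mathcal F$, $k\to\infty$ and a chain that makes $(1/2-o(1))L$ expected visits to $H$ at positions of $J_k(H)$, with enough neighbours outside $H$. Since (R1) does not apply, the block has at least $L/3$ positions in $J_k(H)\setminus J_{L'}(H)$. Such blocks therefore cover $o(d)$ positions.

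By Proposition~\ref{nocore}(d) and $\mu(Z)\le2$, the other blocks governed by (R3) all satisfy (ii), or all satisfy (iii) with a non-degenerate core. If the expected proportion of steps in $H$-blocks tends to $0$ with $\eps$, we obtain \eqref{dichotomy}.

\paragraph{The absorber.}
Otherwise, for arbitrarily small $\eps$, the blocks of one $H\in\mathcal F$ cover a proportion $c$ of the half with probability $c$, where $c>0$ does not depend on $\eps$. Designate all steps except those in the interior of these blocks, and delete the interiors to form gaps.

Enlarge $\eta$ so that far blocks have hazard $o(1)$ everywhere. After $t$ steps, $p\ge1-t/(2d)-o(1)$ everywhere. So the designated hazard is at most $\log2-s+o(1)$, where $2sd$ is the total length of the gaps. Lemmas~\ref{clock} and~\ref{process}(c) give (ii) and (iii).

Finally let $\eps\to0$ slowly, and fix a typical outcome of the first phase as the start. A returning pair still returns in the limit. The limit is a trap, since the conditions `not independent' and `$\mu(Y)<2$' in the limit imply the same for small $\eps$. We have found an absorber, a contradiction. This proves \eqref{dichotomy}.

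\paragraph{Combining the halves.}
By \eqref{dichotomy} and Proposition~\ref{nocore}, one half is nearly directed, the other is nearly antidirected, and there is a non-degenerate antidirected core $Z=I\cup M\cup O$. Choose a typical $x\in M$.

The nearly antidirected half can be embedded inside $Z$ by near blocks alone, with load $1/2+o(1)$. Use Lemma~\ref{local}(a) on antidirected blocks, returning to $M$ after each, and stay in $M$ on the few other blocks. By Lemma~\ref{merge}(a), $Z$ is bad for the nearly directed half. Now \eqref{dichotomy} contradicts Proposition~\ref{nocore}(d).
\end{proof}

\subsection{Passing to the other half}

Call an absorber \emph{full} for a couple if almost all positions of its gaps lie in that couple. By restricting its event of positive probability, we may assume that this always holds, or always fails by $\Omega(d)$ positions.

\begin{lemma}\label{transfer}
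Suppose $H$ has an absorber with start $Q$, and let $F$ have sufficiently small measure. The following hold on the other side of $Q$.
\begin{enumerate}[(a)]
\item If $H$ is rigid, there is a skeleton avoiding $F$. It is a skeleton for $H$, or, if the absorber is full for a couple, for a member of that couple.
\item If $H$ is flexible, this half is nearly antidirected. Moreover, for any rule that inserts $o(d)$ steps inside $H$ into the $H$-walk while leaving $cd$ choices per step, some run gives a skeleton avoiding $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For now, if $H$ is flexible, assume that the half is nearly antidirected. Run the $H$-walk, leaving gaps, and let the \emph{score} be its number of misses. If the absorber is full for $(A,B)$, run instead the walk of whichever of $A,B$ has had fewer misses so far, and let the score be the smaller number of misses. In all cases we embed $O(1)$ vertices per point scored, plus $o(d)$.

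Consider the game in which an opponent forbids $\gamma d$ vertices before each step, and we win if we score $\gamma d$. Suppose the opponent wins for every constant $\gamma>0$, and hence for some $\gamma=o(1)$. Playing against that strategy while avoiding $F$ gives the required skeleton. (For a couple, keep the member with $o(d)$ misses. Gaps of the other member leave the couple at only $o(d)$ positions, which we fill.)

So suppose we win for a constant $\gamma$. Every winning state then has more than $\gamma d$ winning moves. Choose among them uniformly, avoiding the fixed part of the absorber, until we have scored $\eps d$, where $\eps$ is a sufficiently small constant. If fewer than $2\eta d$ positions were skipped, fill them at random. Continue with the ordinary plan. This plan has error $O(\eps/\gamma)$.

Let $\mathcal S$ consist of the classes and their intersections with neighbourhoods of vertices in the trap or couple, together with the sets $N^\sigma(h)\cap Y_\sigma$. Take $W\supseteq\bigcup\mathcal S$. By Lemmas~\ref{process}, \ref{noescape} and~\ref{merge}(a), we can choose our branch and the absorber disjoint, with the following properties.
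\begin{itemize}
\item There are $O(\eps d)$ gaps, of total length $2s'd$ say, where $s'\ge s$.
\item Each $S\in\mathcal S$ has at least $s'|S|-O(\eps d)$ unused vertices.
\item At most $d-\Omega(\eps d)$ positions lie in $H$, and likewise in its partner if the absorber is full.
\end{itemize}

If $H$ is rigid, every other class has linearly many spare vertices too. Indeed, it has measure greater than $1$, or a linear part of the absorber's gaps does not use it. For a full absorber, the latter holds for the other classes together.

If $H$ is flexible, there are $o(d)$ gaps. So $o(d)$ flips divide the positions between $I$ and $O$ in any desired proportion. This gives linear room unless $\mu(I)=\mu(O)=1/2$. In that case a miss takes the walk out of $H\cup I\cup O$, and it stays outside, as almost every vertex there has neighbours of measure at least $1/2$ there, of each sign. So the three classes together have linear room, and $O(\eps d)$ further flips give each of them a share.

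Now fill the first and last pair of each gap, and then the other positions, greedily. For pairs $(\sigma,\sigma)$, note that the used vertices end only $o(d^2)$ of the relevant steps. This embeds $P$, a contradiction.

It remains to treat a flexible trap when the half has $\Omega(d)$ straight positions. Say $\mu(O)\le1$. There are $\Omega(d)$ disjoint intervals of bounded length, each with two straight positions well inside it. In each, the $H$-walk can be made to have more misses than doubles. Indeed, if it has no miss, all straight positions lie in $H$ and have the same parity, so one of them has signs $(+,+)$. One double just before it places it in $O$. The next position is a sink outside $H\cup O$, and \eqref{closed} gives a second miss.

Use this walk with probability $\eps$ in each near block, and the ordinary chain otherwise. As far blocks avoid the classes, the three properties above hold again, and we embed $P$ as before.
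\end{proof}

\section{Exact counting: The proof of Theorem~\ref{main}}\label{sec:proof}

Let $H$ be a trap with an absorber, as given by Proposition~\ref{absorber}. If $H$ is rigid, the preparation below is carried out for all traps reached from $H$ by passing to a partner at most four times.

\subsection{Preparation}

\paragraph{Cherries.}
A \emph{relation} $(Y,\sigma,S)$ is the set of $\sigma$-steps from a class $Y$ that end outside $S$. It is \emph{rich} if it has $\Omega(d)$ disjoint steps, and \emph{poor} otherwise. We consider $(O,-,H)$ and $(I,+,H)$ whenever $O$ and $I$ are classes, and two more relations in Section~\ref{sec:flex}.

Take a maximal matching in each poor relation, and delete the null set $X$ of their vertices from all classes. All steps of poor relations now end in $X$. For each poor relation $(Y,\sigma,S)$, go through the vertices $z\in X$. If $z$ is a $\sigma$-neighbour of two vertices of $Y$ not chosen before, choose them. They are the \emph{leaves} of a \emph{cherry} with \emph{centre} $z$. Almost every vertex of $Y$ then has \emph{all} its $\sigma$-neighbours in $S$ or among these centres. In particular,
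\begin{equation}\label{centres}
\text{a poor relation $(Y,\sigma,H)$ has at least $d-|H|$ centres.}
\end{equation}
A cherry can be placed in a long gap using $Y$, with its centre taking the place of a vertex of $S$.

\paragraph{Companions.}
If $(\sigma,\sigma)$ returns, take a maximal matching of $\sigma$-steps from $H$ to $Y_\sigma$, avoiding $X$ and the other classes. It covers almost all of $H$, since any $O(d)$ vertices of $Y_\sigma$ end $o(d^2)$ such steps. Call the vertex matched to $h$ its \emph{companion}.

Before choosing the cherries, move a null set from $H$ to $X$, so that each $h\in H$ has a companion, is a $\sigma$-neighbour of almost all companions, and has $o(d)$ $\sigma$-neighbours among the companions and the other classes. Call $h$ \emph{low} if it has fewer than $c'd$ $\sigma$-neighbours outside $H$. By \eqref{avg}, the low vertices have measure at most $2c'$. Choose the constant $c'$ much smaller than $c(H)$ and the measures of the matchings in rich relations.

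\medskip
We \emph{reserve} $X$, the leaves and the companions of low vertices. From now on, walks and skeletons avoid reserved and used vertices, unless we say otherwise. The next lemma uses the switching argument of Sauer and Spencer~\cite{ss}.

\begin{lemma}\label{fill}
Consider a partial embedding of $P$ with $o(d)$ vertices, none of them a reserved companion. Suppose its missing positions lie in gaps, possibly after flips and insertions of paths with ends in the classes. Suppose we can choose disjoint sets of unused vertices, one in each class, each of linear size and at least as large as the number of missing positions in that class. Then the embedding extends to $P$.
\end{lemma}

\begin{proof}
Greedily replace the $o(d)$ companions that have been used. The middle of a pair $(\sigma,\sigma)$ will be the companion of the preceding vertex. Each requirement now concerns two positions, and each vertex at one of them is incompatible with only $o(d)$ vertices at the other.

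Add dummy positions, and choose a bijection from the positions of each class to its set, violating as few requirements as possible. A position in a violated requirement can be swapped with all but $o(d)$ positions of its class so that neither is in a violated requirement afterwards. So there is no violation.
\end{proof}

\subsection{Rigid traps}

Put $\alpha=\max\{d-|H|,0\}$. A partial embedding with no double and at least $2\alpha$ misses has at most $|H|$ positions in $H$.

\begin{lemma}\label{harvest}
Let $J$ be an interval with $\alpha+1\ll|J|=o(d)$. In at least one direction, we can embed $J$ from any given vertex outside $H$, with no double and at least $2\alpha$ misses. If no pair $(\sigma,\sigma)$ returns, both directions work. The embedding uses reserved vertices only in cherries, and has $O(\alpha)$ doubles in each partner.
\end{lemma}

\begin{proof}
Split $J$ into windows of length $20$ and follow the $H$-walk. A window without a miss is covered by returning pairs. If no pair $(\sigma,\sigma)$ returns, it therefore contains three successive returning pairs of the form $(\sigma,-\sigma)$.

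Suppose instead that $(+,+)$ returns. Then $(+,-)$ does not. A pair $(-,-)$ also yields a miss, because we can go from $H$ to $I$ and on to an in-neighbour outside $H$. So in a window without a miss, every second sign is $+$. If this holds in both directions, the window is antidirected. Hence in one direction, half of the windows yield a miss or three pairs as above.

Consider three such pairs, with signs $\sigma_1,\dots,\sigma_6$. If the relation of one of them is rich, use one of its steps to get a miss. Otherwise we get two misses from a single centre. If $\sigma_3=\sigma_1$ or $\sigma_5=\sigma_3$, traverse a cherry. If not, then both $(+,-)$ and $(-,+)$ return, and $\sigma_4=\sigma_5$. Go from $H$ through a leaf to its centre, which gives one miss, and resume the $H$-walk. Either it stays outside $H$, or it enters $H$ before the pair $(\sigma_4,\sigma_5)$, which does not return. Both give a second miss.

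By \eqref{centres}, the centres last until we have $2\alpha$ misses.
\end{proof}

For each couple $(A,B)$ for which $(B,-,A)$ and $(A,+,B)$ are poor, we reserve a few more vertices. Let $A^+$ and $B^+$ be $A$ and $B$ together with the respective centres. Put $n=2d-|A^+\cup B^+|$. By \eqref{centres}, $n\le|A^+\cap B^+|$. Every vertex has $2d$ neighbours, so we can choose $n$ vertices $z\in A^+\cap B^+$ with distinct neighbours $z'\notin A^+\cup B^+$. Reserve the vertices $z'$.

Lemma~\ref{transfer} gives a skeleton $S_1$. We may shorten a skeleton by any $o(d)$ positions at its inner end, so that it begins at an unreserved vertex outside its trap. Do so, and walk from there across the middle of $P$. Applying Lemma~\ref{transfer} to $S_1$ gives a skeleton $S_2$ on the other side.

Let $J$ be an interval of length $o(d)$ around the middle, containing the walk between the skeletons. We take it much longer than all the null quantities so far, including the number of straight positions if that is $o(d)$.

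\paragraph{Case 1: one of $S_1,S_2$ is not full.}
Let $H$ be its trap. If some $(\sigma,\sigma)$ returns, then $H$ has no partner, so both skeletons are for $H$ and neither is full. Hence we can always choose a non-full skeleton for $H$ such that Lemma~\ref{harvest} applies in the direction away from it.

Keep the part of that skeleton outside $J$, and embed $J$ by Lemma~\ref{harvest}, continuing to a vertex outside $H$. Lemma~\ref{transfer} gives a new skeleton for $H$ on the other side. Now at most $|H|$ positions lie in $H$, and every other class has linear room. Lemma~\ref{fill} embeds $P$.

\medskip
From now on both skeletons are full, so $P$ is nearly antidirected. Let $S_1$ be full for $(A,B)$. In each remaining case we keep a skeleton that is full for $(A,B)$, embed a middle interval, and apply Lemma~\ref{transfer}. Neither skeleton has a double in $A$ or $B$, and the other classes have linear room. So only the counts for $A$ and $B$ matter.

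\paragraph{Case 2: $S_2$ is full for another couple.}
Say this couple contains $A$ but not $B$. Keep a sufficiently long initial part of $S_2$, of length $o(d)$, and fill its gaps. It gives far more misses for $B$ than we need. Then apply Lemma~\ref{harvest} to $A$, and finish by Lemmas~\ref{transfer} and~\ref{fill}.

\paragraph{Case 3: both are full for $(A,B)$.}
Now we may embed $J$ in either direction. Split the positions into the $d$ \emph{cells} $\{2i-1,2i\}$, and split $J$ into windows of length $20$. We can choose the direction so that in a third of the windows, the word is antidirected and the sources come second in their cells. We can equally arrange that they come first. Call these windows \emph{good}. We follow the $A$-walk, deviating only in good windows.

Suppose one of the two relations is rich; by symmetry, let it be $(A,+,B)$. Let sources come second. In each good window we create a cell that avoids $A$ or avoids $B$. This is automatic unless the walk alternates between $A$ and $B$. If it does, take a step from $A$ to some $z\notin B$. If $z\in A$, this double straddles two cells, and we continue to an in-neighbour outside $A\cup B$.

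After half of the good windows, one of the two sets is avoided by $\Omega(|J|)$ cells, and no cell has two vertices in the same set. Apply Lemma~\ref{harvest} to the other set on the rest of $J$. Along an interval without doubles, $2\alpha$ misses give $\alpha$ cells avoiding the set. So both counts are correct, and we finish as before.

Suppose finally that both relations are poor. We ensure that at most $d$ positions lie in $A^+$, at most $d$ lie in $B^+$, and at least $n$ lie outside $A^+\cup B^+$. Hall's theorem then lets us assign the unused centres to $A$ and $B$ so that both have enough vertices. We place their cherries in the full skeleton and apply Lemma~\ref{fill}.

In a good window, either the walk leaves $A\cup B$, which provides an outside vertex, or we can use one of the $n$ pairs $z,z'$ in a path
\[
a\to z\leftarrow z'\qquad\text{or}\qquad b\leftarrow z\to z',
\]
where $a\in A$ and $b\in B$ are leaves at $z$. Call a path of the first kind \emph{sticky} if $z'$ has at most $d/2$ out-neighbours outside $A$. Call one of the second kind sticky if $z'$ has at most $d/2$ in-neighbours outside $B$. By symmetry, we may assume that there is a sticky path of the first kind, or no sticky path at all.

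Let sources come second. Then no cell has two vertices of $A^+$. The only cells with two vertices of $B^+$ are the cells $\{b,z\}$ in paths of the second kind. If such a path is not sticky, we continue from $z'$ outside $B$, and the next cell avoids $B^+$. If it is sticky, we may have to put a vertex of $B$ second in that cell. But before the next path is used, $B$ must come first in a cell again. As there are no doubles in between, some cell in between avoids $B^+$.

So the count for $B^+$ exceeds $d$ by at most one, and only if there are sticky paths. In that case, begin with a sticky path of the first kind. Continue from $z'$ to $A$, and then to an in-neighbour outside $A\cup B$. This gives one more cell avoiding $B^+$, and completes the rigid case.

\subsection{Flexible traps}\label{sec:flex}

Two applications of Lemma~\ref{transfer}(b) show that $P$ is nearly antidirected. Let $\chi$ be $1$ on sinks, $-1$ on sources and $0$ on straight positions. For even $t^*$, \emph{mark} the even positions up to $t^*$ and the odd positions after it. There are $d$ marks.

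The sum of $\chi$ over the unmarked positions changes by at most $2$ when $t^*$ increases by $2$. Its values at $t^*=0$ and $t^*=2d$ add up to $-1$, $0$ or $1$. So we can fix $t^*$ for which this sum is $-1$, $0$ or $1$.

The \emph{marked walk} is the $H$-walk with one extra rule: if it is in $H$ and the next position is marked, it stays in $H$. Near $t^*$ this may require three consecutive vertices in $H$. That is possible if $H$ is a hub. Otherwise we move the middle mark to the preceding position, which is harmless since then $\mu(I),\mu(O)>1/2$.

We build a partial embedding in three stages. Lemma~\ref{transfer} gives a skeleton of the marked walk, which we shorten to begin inside a gap. From there we embed a sufficiently long middle interval of length $o(d)$. Then Lemma~\ref{transfer} gives a skeleton of the marked walk on the other side. Each of $I$ and $O$ receives $d/2+o(d)$ positions.

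An \emph{excursion} is a maximal interval outside $H$, other than a single source in $I$ or sink in $O$. Its \emph{gain} is the number of marks it covers, minus one if the following position is unmarked. An excursion of length $k$ has gain at least $\lfloor(k-1)/2\rfloor$. If $G$ is the total gain, then $d-G$ positions lie in $H$. Centres standing in for vertices of $H$ are counted with $H$.

\paragraph{Detours.}
We can include any $o(d)$ disjoint antidirected paths of bounded length that start at a source in $H$. Before building the skeletons, extend each one by the marked walk along an antidirected word with marked sources. Stop when it is in $H$ at a mark, or after $100$ steps. Reserve these \emph{detours}.

A detour that has returned is placed later in a gap using $O$. The others are used in the middle interval. This costs at most one extra position in $H$ each, which we subtract from a gain of more than $40$.

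Suppose $(O,-,H)$ is rich. A path $h\to o\leftarrow z$ with $z\notin H$ gives a detour of positive gain, unless the walk enters $H$ right after $z$. Two paths of the latter kind combine to
\[
h\to o\leftarrow z\to h'\leftarrow z_2\to o_2\leftarrow h'',
\]
which saves one position in $H$ and counts as gain $1$. So we can make $G$ much larger than any given null quantity. The same holds if $(I,+,H)$ is rich.

\medskip
Let $a$ and $b$ be the numbers of positions in $O$ and $I$. By symmetry, there are two cases.

\paragraph{Case 1: $\mu(I)>1/2$.}
If $(O,-,H)$ is poor, let $H^+$ be $H$ together with its centres. If it is rich, let $H^+=H$, and make $G$ much larger than $|d-|H||+1$, and than $|d/2-|O||$ if that is $o(d)$. Write $|H^+|=d+s$. The number of spare vertices in $H^+$ is $S=s+G\ge0$. If $\mu(O)>1/2$, we place the cherries and apply Lemma~\ref{fill}. So assume $\mu(O)=1/2$.

If the relation is poor, keep $d$ out-edges at each vertex of $H^+$. On average, at least $(d+1)/2-s-|O|$ of them end outside $H^+\cup O$. These edges form a bipartite graph of maximum degree at most $|H^+|$. By K\H onig's theorem they contain a matching of size
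\[
g=\max\{\lceil(d+1)/2\rceil-s-|O|,\,0\}.
\]
Turn each of its edges $xx'$ into a detour, entering $x$ through a leaf if $x$ is a centre. If $x'$ has $d/4$ in-neighbours in $H$, return to $H$ at once. Otherwise continue outside $H\cup O$. A detour of gain zero then replaces at least one position in $O$ and adds none. If the relation is rich, put $g=0$. We claim that
\begin{equation}\label{balance}
a\le(d+1)/2-g+O(G).
\end{equation}

Give a position the score $1$ in $O$, $0$ in $H^+$, and $-1$ elsewhere. The total score is $2a-d-G$. We compare it with the sum of $\chi$ over the unmarked positions. The two agree outside the excursions and the positions of $H$ next to them. An excursion of positive gain changes the difference by a bounded multiple of its gain. Each of the $g$ detours that has gain zero lowers it by at least $2$.

Any other excursion of gain zero consists of two vertices $y,y'$, with $y$ at a straight position. It is followed by an unmarked position $t$ in $H$. The walk chooses $y'\notin O$. If $y\notin O$, the score is $-2\le\chi(t)$. If $y\in O$, the score is $0$. By \eqref{closed}, whose exceptional vertices we avoid, the last edge goes from $y'$ into $H$. So $t$ is not a source, and $\chi(t)\ge0$. This proves \eqref{balance}.

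It follows that $a\le|O|+CS$ for a constant $C$. Make $S$ flips, each removing $C$ positions from $O$. The class $I$ still has linear room. Place the cherries and apply Lemma~\ref{fill}.

\paragraph{Case 2: $\mu(I)=\mu(O)=1/2$.}
Let $Z=H\cup I\cup O$. As noted in the proof of Lemma~\ref{transfer}, a walk that leaves $Z$ through typical vertices never returns. This has two consequences. First, every excursion of the marked walk that starts at a straight position reaches an end of $P$, and so has positive gain. Second,
\begin{equation}\label{noexit}
\text{no start beginning at our skeleton ends in a sink with $o(d)$ in-neighbours in $H\cup I$,}
\end{equation}
since the walk would leave $Z$ from there, contrary to Lemma~\ref{transfer}(b). The symmetric statement holds for sources.

By \eqref{closed} and \eqref{noexit}, the relations $(H,+,H\cup O)$ and $(H,-,H\cup I)$ are poor. Include them in the preparation. Let $H^*$ consist of $H$ and all centres for $(O,-,H)$ and $(I,+,H)$. Let $O^*$ and $I^*$ consist of $O$ and $I$ together with the centres outside $H^*$ for the two new relations. Almost every vertex of $H$ has all its neighbours in these three sets, so
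\begin{equation}\label{total}
|H^*|+|O^*\cup I^*|\ge2d .
\end{equation}

Write $|H^*|=d+s$ and $S=s+G$. Suppose $(O,-,H)$ and $(I,+,H)$ are poor, and let $H^+\subseteq H^*$ be as in Case 1. A vertex outside $H^*\cup O^*$ has $o(d)$ in-neighbours in $H\cup I$. By \eqref{noexit}, it is not an out-neighbour of $H^+$. Averaging over $H^+$ gives $|O^*|\ge(d+1)/2-s$. The same bound holds for $|I^*|$. If one of the two relations is rich, we make $G$ large instead.

By the choice of the marks, $a,b\le(d+1)/2+O(G)$. So in both situations $S\ge0$, and with \eqref{total} we have
\[
a\le|O^*|+CS,\qquad b\le|I^*|+CS,\qquad a+b\le|O^*\cup I^*|+S
\]
for a constant $C$. Make exactly $S$ flips, which lowers $a+b$ by $S$. If $a>|O^*|+S$, let them remove exactly $a-|O^*|$ positions from $O$, and proceed symmetrically if $b>|I^*|+S$. Otherwise use flips with $j=1$, divided between $O$ and $I$ so as to remove each excess.

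Afterwards $a\le|O^*|$, $b\le|I^*|$ and $a+b\le|O^*\cup I^*|$, and exactly $|H^*|$ positions lie in $H$. By Hall's theorem we can assign the centres so that every class has enough vertices. Place their cherries and apply Lemma~\ref{fill}.

\medskip
In every case $P$ embeds in $D$. This contradiction proves Theorem~\ref{main}. \qed

\section{Conclusion}\label{sec:concl}

\paragraph{Short paths.}
Conjecture~\ref{conj} remains open for $k<2d_0$. The exact results in~\cite{chz,gl,jackson} hold for all $k$, but treat particular orientations. It would be interesting to know whether inequality \eqref{key} has an integral counterpart that gives the conjecture for every $k$.

\paragraph{Oriented trees.}
The path on $2d$ vertices has independence number $d$, and every oriented tree of independence number at most $d$ embeds in the blow-up of a directed triangle with parts of size $d$. Does minimum semidegree $(1+o(1))d$ force every such tree of bounded maximum degree? The results of~\cite{sz} give a positive answer for antidirected trees with a perfect matching in dense hosts. A first step would be a version of Lemma~\ref{local} for branching walks.

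\begin{thebibliography}{99}

\bibitem{ag} Ahlswede, R. and G\'acs, P., Spreading of sets in product spaces and hypercontraction of the Markov operator, {\em Annals of Probability} {\bf 4} (1976), 925--939.

\bibitem{chz} Chen, B., Hou, X. and Zhou, X., Paths with two blocks in oriented graphs of large minimum semidegree, 2025.

\bibitem{dirac} Dirac, G. A., Some theorems on abstract graphs, {\em Proceedings of the London Mathematical Society} {\bf 2} (1952), 69--81.

\bibitem{es} Elek, G. and Szegedy, B., A measure-theoretic approach to the theory of dense hypergraphs, {\em Advances in Mathematics} {\bf 231} (2012), 1731--1772.

\bibitem{thom} An elementary proof of Thomass\'e's directed path conjecture, arXiv:2612.09406.

\bibitem{eg} Erd\H os, P. and Gallai, T., On maximal paths and circuits of graphs, {\em Acta Mathematica Academiae Scientiarum Hungaricae} {\bf 10} (1959), 337--356.

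\bibitem{gl} Gao, Y. and Lo, A., Long antipaths in oriented graphs, arXiv:2607.24738.

\bibitem{gs} Grzesik, A. and Skrzypczyk, M., Antidirected paths in oriented graphs, arXiv:2506.11866.

\bibitem{ht} Havet, F. and Thomass\'e, S., Oriented Hamiltonian paths in tournaments: a proof of Rosenfeld's conjecture, {\em Journal of Combinatorial Theory, Series B} {\bf 78} (2000), 243--273.

\bibitem{jackson} Jackson, B., Long paths and cycles in oriented graphs, {\em Journal of Graph Theory} {\bf 5} (1981), 145--157.

\bibitem{km} Kathapurkar, A. and Montgomery, R., Spanning trees in dense directed graphs, {\em Journal of Combinatorial Theory, Series B} {\bf 156} (2022), 223--249.

\bibitem{kelly} Kelly, L., Arbitrary orientations of Hamilton cycles in oriented graphs, {\em Electronic Journal of Combinatorics} {\bf 18(1)} (2011).

\bibitem{ks} Klimo\v sov\'a, T. and Stein, M., Antipaths in oriented graphs, {\em Discrete Mathematics} {\bf 346} (2023).

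\bibitem{ptttt} Penev, I., Taruni, S., Thomass\'e, S., Trujillo-Negrete, A. and Tyomkyn, M., Two-block paths in oriented graphs of large semidegree, arXiv:2503.23191.

\bibitem{pt} Popov, S. and Teixeira, A., Soft local times and decoupling of random interlacements, {\em Journal of the European Mathematical Society} {\bf 17} (2015), 2545--2593.

\bibitem{rxy} Ren, X., Xue, Y. and Yang, A., An asymptotic form of Thomass\'e's directed path conjecture, arXiv:2611.29486.

\bibitem{ss} Sauer, N. and Spencer, J., Edge disjoint placement of graphs, {\em Journal of Combinatorial Theory, Series B} {\bf 25} (1978), 295--302.

\bibitem{survey} Stein, M., Tree containment and degree conditions, in {\em Discrete Mathematics and Applications}, Springer (2020), 459--486.

\bibitem{st} Stein, M. and Trujillo-Negrete, A., Oriented trees in digraphs without oriented $4$-cycles, arXiv:2411.13483.

\bibitem{sz} Stein, M. and Z\'arate-Guer\'en, C., Antidirected subgraphs of oriented graphs, arXiv:2212.00769.

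\bibitem{thomason} Thomason, A., Paths and cycles in tournaments, {\em Transactions of the American Mathematical Society} {\bf 296} (1986), 167--180.

\end{thebibliography}
\end{document}
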